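\documentclass[reqno,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools,mathrsfs}
\usepackage{fullpage,enumitem,hyperref,cite}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\let\leq\leqslant
\let\geq\geqslant
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
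\newcommand{\cO}{\mathcal{O}}
\newcommand{\w}{\mathsf{w}}

\title{Euclidean invariance of continuum limits of lattice gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that rotational symmetry is restored in the continuum limit of lattice gauge theory, for every compact structure group and in every dimension $d\geq 3$. More precisely, for the Wilson action with free boundary conditions, any translation invariant and tempered limit of the correlation functions of a local scalar observable is invariant under the Euclidean group, provided that its two-point function is $o(|x|^{-d-6})$ at the origin. Nothing is assumed about the couplings. As an application, we obtain rotation invariant subsequential scaling limits of the critical three-dimensional Ising model, which is dual to $\Z_2$ lattice gauge theory. The proof combines corner transfer matrices with Liouville's theorem.
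\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Lattice gauge theories \cite{wilson} are meant to approximate quantum field theories in the continuum. This is the motivation behind the weak coupling analysis of Wilson loops by Chatterjee \cite{c2020}, Forsstr\"om, Lenells and Viklund \cite{flv}, and Cao \cite{cao}, and it is the standard approach to the Yang--Mills existence problem \cite{jw,c2019,seiler}.

To define a relativistic quantum field theory, a limit of lattice correlation functions should satisfy the Osterwalder--Schrader axioms \cite{os1,os2}. Reflection positivity is inherited from the lattice \cite{osei}. Rotation invariance is not, since the lattice is preserved by only finitely many rotations about a point. The missing symmetry is expected to reappear in the limit. This is supported by perturbation theory \cite{symanzik} and by simulations \cite{lr}, but estimates that give compactness of the correlation functions do not by themselves say anything about it. The same difficulty is well known for the critical Ising model in three dimensions, see \cite{dc}.

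In this paper we show that rotation invariance is automatic. It follows from the form of the lattice action, together with a bound on the two-point function that is weaker than the one predicted by asymptotic freedom.

\subsection{Lattice gauge theories with Wilson action}
Fix $d\geq3$ and let $B_N=[-N,N]^d\cap\Z^d$. Let $G$ be a closed subgroup of the unitary group $U(q)$. A gauge field assigns a matrix $U_{xy}\in G$ to each oriented edge $(x,y)$ of $B_N$, in such a way that $U_{yx}=U_{xy}^{-1}$. For a plaquette $p$, let $U_p$ be the product of these matrices around $p$.

At no extra cost we allow a matter field $\phi\colon B_N\to\C^q$, whose single-site distribution is a compactly supported $G$-invariant probability measure $\nu$. For $\beta\geq0$ and $\kappa\in\R$, we study the probability measure
\begin{equation}\label{eq: measure}
 d\mu=\frac1Z\exp\Bigl(\beta\sum_p\Re\Tr U_p+\kappa\sum_{\{x,y\}}\Re\langle\phi_x,U_{xy}\phi_y\rangle\Bigr)\prod_{\{x,y\}}dU_{xy}\prod_x d\nu(\phi_x).
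\end{equation}
Here $dU_{xy}$ is Haar measure, and the sums run over the unoriented plaquettes and edges of $B_N$. As in \cite{c2020,flv}, the boundary conditions are free.

The choice $\kappa=0$ gives pure gauge theory. This includes the groups $\Z_n\subset U(1)$ of \cite{flv} as well as $SU(2)$ and $SU(3)$. If $G=\{1\}$ and $\nu$ is uniform on $\{-1,1\}$, we get the Ising model.

\subsection{Main result}
A \emph{test function of degree $n$} is a smooth complex function on $(\R^d)^n$ whose support is a compact subset of $\{x_i\neq x_j\text{ for all }i\ne j\}$. Test functions of degree $0$ are constants. An isometry $g$ of $\R^d$ acts by $(gf)(x_1,\dots,x_n)=f(g^{-1}x_1,\dots,g^{-1}x_n)$, and $\tau_s$ denotes translation by $s\in\R^d$.

For each $k\geq1$, let $\mu_k$ be a measure of the form \eqref{eq: measure} on a box $B_{N_k}$, with expectation $\E_k$. All parameters may depend on $k$. Let $a_k>0$ be lattice spacings with $a_k\to0$ and $a_kN_k\to\infty$.

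Let $\cO_k$ be a bounded real observable that depends only on the variables within distance $o(1/a_k)$ of the origin. We assume that $\cO_k$ is a \emph{lattice scalar}, meaning that it is invariant under permutations and sign changes of the coordinates. The main example is the renormalized action density
\[
 \cO_k=b_k\sum_{p\ni0}\Re\Tr U_p-c_k,\qquad b_k,c_k\in\R,
\]
but any real symmetrized polynomial in Wilson loops of diameter $o(1/a_k)$ near the origin will do. Write $\cO_k(x)$ for the translate of $\cO_k$ to $x\in\Z^d$. For a test function $f$ of degree $n$ and all large $k$, set
\[
 \Phi_k(f)\coloneqq a_k^{dn}\sum_{x_1,\dots,x_n\in\Z^d}f(a_kx_1,\dots,a_kx_n)\,\cO_k(x_1)\cdots\cO_k(x_n).
\]

\begin{definition}
If $S(f)\coloneqq\lim_{k\to\infty}\E_k[\Phi_k(f)]$ exists for all test functions $f$ of all degrees, we call $S$ a \emph{continuum limit}.
\end{definition}

By the Banach--Steinhaus theorem, the restriction $S_n$ of $S$ to degree $n$ is a distribution. The following is our main result.

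\begin{theorem}\label{theorem: main}
Let $S$ be a continuum limit with the following properties.
\begin{enumerate}[label=\textnormal{(H\arabic*)}]
\item\label{H1} $S$ is translation invariant.
\item\label{H2} For all test functions $f$ and $g$, $S(f\otimes\tau_sg)$ grows at most polynomially as $|s|\to\infty$.
\item\label{H3} The distribution $S_2$ is given by a function $S_2(x_1-x_2)$ which is locally bounded on $\R^d\smallsetminus\{0\}$, and
\[
 S_2(x)=o\bigl(|x|^{-d-6}\bigr)\qquad\text{as }x\to0.
\]
\end{enumerate}
Then $S(gf)=S(f)$ for every isometry $g$ of $\R^d$ and every test function $f$ of every degree.
\end{theorem}

Conditions \ref{H1} and \ref{H2} are part of the Osterwalder--Schrader axioms. The only short-distance assumption is \ref{H3}, and it involves the two-point function alone. In four dimensions it reads $S_2(x)=o(|x|^{-10})$, whereas asymptotic freedom predicts that the two-point function of the Yang--Mills action density is of order $|x|^{-8}$ up to logarithms. Thus any translation invariant, tempered continuum limit of this field with the predicted singularity is Euclidean invariant.

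For the Ising model, the existence of limits and the hypotheses of the theorem can be deduced from known inequalities. Let $\langle\cdot\rangle$ be the infinite volume free state of the Ising model on $\Z^d$ at its critical point. Denote the spins by $\sigma_x$, and let $\Gamma(n)\coloneqq\langle\sigma_0\sigma_{ne_1}\rangle$. When $d=3$, the spin is the disorder field of $\Z_2$ lattice gauge theory \cite{wegner}.

\begin{corollary}\label{corollary: ising}
Let $d\geq3$, and let $L_k\to\infty$ be integers such that, for some $C<\infty$ and $\gamma<d+6$,
\begin{equation}\label{eq: regular scales}
 \Gamma(n)\leq C(L_k/n)^\gamma\,\Gamma(L_k),\qquad 1\leq n\leq L_k .
\end{equation}
Put $a_k=1/L_k$ and $\cO_k=\Gamma(L_k)^{-1/2}\sigma_0$. Then, along a subsequence, $\langle\Phi_k(f)\rangle$ converges for all test functions $f$, and every such limit is invariant under all isometries of $\R^d$.

Moreover, sequences satisfying \eqref{eq: regular scales} exist. They can be chosen so that each limiting two-point function is non-zero and tends to zero at infinity.
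\end{corollary}

In particular, suppose that the critical exponent $\eta$ exists in the sense that $\Gamma(n)\asymp n^{2-d-\eta}$. Then $\eta\leq1$ by \eqref{eq: ising bounds} below, so every sequence $L_k\to\infty$ satisfies \eqref{eq: regular scales}, and all subsequential scaling limits are rotation invariant.

\begin{remark}\label{remark: infinite volume}
One may also take the infinite volume limit first, provided that it exists for each $k$. Indeed, choose $N_k\geq k^2/a_k$ so large that every product of at most $k$ factors $\cO_k(x)$ with $|x|\leq k/a_k$ has an expectation within $1/k$ of its infinite volume value. This does not change $S$. If the infinite volume states are translation invariant, then \ref{H1} follows from the equicontinuity of a convergent sequence of distributions. For $G=\Z_n$, existence and translation invariance of these states is \cite[Theorem 4.1]{flv}.
\end{remark}

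\begin{remark}
The exponent in \ref{H3} is the best that the method can give. The proof uses the model only through the decomposition in Section~\ref{sec: corner}, which is also available for the massless lattice free field $\varphi$ with zero boundary values. There the lattice scalar $\sum_i\nabla_i^4\varphi$, formed with centered fourth differences, has a limit whose two-point function is a multiple of $(\sum_i\partial_i^4)^2|x|^{2-d}$. This function is homogeneous of degree $-d-6$ and is not radial.
\end{remark}

\begin{remark}
We do not construct a continuum limit of Yang--Mills theory. Theorem~\ref{theorem: main} removes one of the axioms from that problem. It does not treat Wilson loops of macroscopic size. It applies to periodic boundary conditions only when these give the same limit as free ones.
\end{remark}

\subsection{Outline of the proof}
Consider rotations $R_\theta$ in one coordinate plane. The partition function is the trace of the fourth power of a corner transfer matrix $\rho^{1/4}$. This operator is positive, because the action is reflection positive in the diagonal hyperplanes. Conjugation by $\rho^{1/4}$ moves an observable to the next quadrant. Conjugation by $\rho^{\theta/2\pi}$ is therefore a candidate for rotation by the angle $\theta$, and we compare it with the geometric rotation $R_\theta$.

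The two operations agree for $\theta=\pi/2$, so their discrepancy is $\pi/2$-periodic in $\theta$. The diagonal reflections also confine the energy-momentum spectrum to a light cone, which lets us make $\theta$ complex. For a single field, \ref{H3} shows that the discrepancy is $o(e^{4|\Im\theta|})$. By Liouville's theorem it is constant, so the two operations agree for all angles.

The corresponding growth estimate for several fields is not directly available. Instead we use that conjugation respects products. If the two rotations agree on clusters of $n$ fields, then cyclicity of the trace gives rotation invariance for four such clusters placed in four separate wedges. The light cone allows us to slide an arbitrary configuration of $4n$ points into this position. Invariance in degree $4n$ then supplies the growth estimate for clusters of $2n$ fields, and the argument repeats.

\subsection{Relation to other work}
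For gauge theories, Euclidean invariance has typically been obtained by identifying the limit, as in the theorems of Gross \cite{gross} and Driver \cite{driver} for $U(1)$; see \cite{c2019} for a survey. For planar lattice models there are exact methods, which give conformal covariance of the Ising spin correlations \cite{chi} and rotation invariance of critical random-cluster models \cite{dkkmo}. In four dimensions, Aizenman and Duminil-Copin \cite{adc} proved that scaling limits of the Ising model are Gaussian. We are not aware of an earlier result that gives rotation invariance of all correlation functions for non-abelian theories in four dimensions under hypotheses like ours, or for the critical Ising model in three dimensions.

Several ideas in the proof have a long history. Reflection positivity in lattice hyperplanes is developed in \cite{osei,fils}. Corner transfer matrices are due to Baxter \cite{baxter}, and Thacker \cite{thacker} interpreted them as lattice Lorentz boosts in integrable models. Their continuum counterpart is the modular operator of a wedge, which generates the boosts by the Bisognano--Wichmann theorem \cite{bw}. Borchers \cite{borchers} showed, without assuming Lorentz invariance, that the modular group acts on translations as the boosts do.

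It has also long been known that locality and the spectrum condition impose a partial Lorentz covariance. Streater \cite{streater} and Bros, Epstein and Glaser \cite{beg} showed that Wightman functions with these properties are finite sums of covariant ones. Borchers and Buchholz \cite{bb} proved that the lower boundary of the spectrum is Lorentz invariant. Our use of complex angles is in the spirit of these works. We also recall having seen the statement that a homogeneous two-point kernel of low degree on $\R^3$ is radial if it is reflection positive in all nine lattice mirrors. We cannot give a reference for it, and we claim no priority for that special case.

What we add is a way of deriving exact invariance of all correlation functions from the lattice measure, using a bound on the two-point function alone.

\subsection{Organization of the paper}
Section~\ref{sec: preliminaries} fixes notation and lists the results from analysis that we need. In Section~\ref{sec: corner} we write expectations as traces, and in Section~\ref{sec: cone} we derive the light cone condition. The two notions of rotation are compared in Section~\ref{sec: covariant}. Theorem~\ref{theorem: main} and Corollary~\ref{corollary: ising} are proved in Section~\ref{sec: proof}.

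\section{Preliminaries}\label{sec: preliminaries}

\subsection{Notation and standing assumptions}
Until Section~\ref{sec: ising}, $S$ is a continuum limit satisfying \ref{H1}--\ref{H3}. Coordinates are written as $x=(x^1,\dots,x^d)$. We let $R_\theta$ be the counterclockwise rotation by $\theta$ in the $(x^1,x^2)$-plane, and we put $R\coloneqq R_{\pi/2}$. The reflections in $\{x^2=0\}$ and $\{x^1=x^2\}$ are denoted by $\Theta$ and $\Theta'$, respectively. We use the open sectors
\[
 \Sigma(\vartheta_1,\vartheta_2)\coloneqq\bigl\{x\in\R^d\colon (x^1,x^2)=r(\cos\vartheta,\sin\vartheta)\text{ with }r>0,\ \vartheta_1<\vartheta<\vartheta_2\bigr\}.
\]

A test function of degree $n$ \emph{lives in} an open set $D\subset\R^d$ if its support lies in $D^n$. In that case, for large $k$, the observable $\Phi_k(f)$ depends only on variables located in $a_k^{-1}D$. If $f$ and $g$ live in disjoint sets, then $f\otimes g$ is a test function and $\Phi_k(f\otimes g)=\Phi_k(f)\Phi_k(g)$.

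Since $\cO_k$ is a real lattice scalar, $\Phi_k$ commutes with complex conjugation and with signed permutations of the coordinates. In particular, $S$ is invariant under signed permutations. It is also symmetric in its arguments. Inner products are linear in the second variable.

\subsection{Three results from analysis}
The first result is a case of the cross theorem, also known as the flat tube theorem; see \cite[Chapter 5]{jp}.

\begin{lemma}\label{lemma: cross}
Let $F$ be continuous on $(0,\infty)^2$. Suppose that, whenever one variable is fixed, $F$ extends in the other variable to a holomorphic function on the right half-plane which is bounded by $C$. Then $F$ extends holomorphically to $\{(u,v)\colon|\arg u|+|\arg v|<\pi/2\}$, and $|F|\leq C$ there.
\end{lemma}

\begin{lemma}[{\cite[Theorem 7.1.1]{lukacs}}]\label{lemma: lukacs}
Let $m$ be a finite positive measure on $\R$. Suppose that $\int e^{isp}\,dm(p)$ agrees, for real $s$ near $0$, with a function $F$ that is holomorphic in the disc $|s|<t$. Then $\int e^{yp}\,dm(p)=F(-iy)$ for $-t<y<t$.
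\end{lemma}

\begin{lemma}[Widder \cite{widder}]\label{lemma: widder}
Let $J$ be an open interval, and let $F$ be a continuous function on $J+J$ such that the kernel $F(a+b)$ is positive semidefinite on $J\times J$. Then $F(s)=\int_\R e^{-sp}\,dm(p)$ for some positive measure $m$.
\end{lemma}

\section{Expectations as traces of corner transfer matrices}\label{sec: corner}

In this section $k$ is fixed and often omitted from the notation.

\subsection{Walls and wedges}
The eight half-hyperplanes at the angles $j\pi/4$ will be called \emph{walls}. They meet in the \emph{spine} $\{x^1=x^2=0\}$, and they cut the box into eight \emph{wedges}. The dihedral group generated by $\Theta$ and $\Theta'$ permutes the wedges simply transitively and fixes the spine pointwise.

Every edge lies in a closed wedge. So does every plaquette, except for those that are parallel to the $(x^1,x^2)$-plane and have a diagonal in a wall. Let $p$ be such a plaquette. Let $M$ and $M'$ be the products of $U$ along the two paths of length two that join its corners in the wall, both starting at the corner nearer to the spine. With $|\cdot|$ the Hilbert--Schmidt norm, we have $\Re\Tr U_p=q-\frac12|M-M'|^2$. Hence, for $\beta>0$,
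\[
 e^{\beta\Re\Tr U_p}=c\int_{\C^{q\times q}}e^{-\beta|M-z_p|^2}e^{-\beta|M'-z_p|^2}\,dz_p
\]
with a constant $c>0$. We regard $z_p$ as an additional variable located in the wall. If $\beta=0$, this step is not needed.

Terms of the action that lie in a wall or in the spine are shared equally among the adjacent wedges. The density of $\mu$ then becomes a product of eight factors, one for each wedge. Each factor depends only on the variables in its closed wedge, and the dihedral group permutes the factors. We absorb $Z^{-1/8}$ into each of them.

\begin{lemma}\label{lemma: rp}
Let $\Theta_\alpha$ be the reflection in a hyperplane $\{x\cdot\alpha=0\}$ of the form $\{x^i=0\}$ or $\{x^i=\pm x^j\}$. If $X$ is a bounded function of the variables in $\{x\cdot\alpha\geq0\}$, then $\E[\Theta_\alpha\bar X\cdot X]\geq0$.
\end{lemma}

\begin{proof}
By symmetry we may assume that the hyperplane is the union of the spine and two opposite walls. Given the variables located in it, the two sides are independent and are mirror images of each other. The conditional expectation of $\Theta_\alpha\bar X\cdot X$ is therefore the squared modulus of that of $X$.
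\end{proof}

\subsection{Transfer matrices}
Fix the variables in the spine. Let $\mathcal K$ and $\mathcal K'$ be the $L^2$-spaces of the remaining variables in the walls at the angles $0$ and $\pi/4$. The dihedral group identifies each of the other walls with one of these two. We define three Hilbert--Schmidt operators by their kernels. In each case we multiply an observable by the factors of the wedges in a given sector and integrate out the variables not located in the two bounding walls. The first argument of the kernel is the configuration in the wall at angle $0$.
\begin{itemize}
\item For an observable $A$ in the closure of $\Sigma(0,\pi/4)$, this gives $T_A\colon\mathcal K'\to\mathcal K$.
\item For an observable $X$ in the closure of $\Sigma(0,\pi/2)$, this gives $[X]\colon\mathcal K\to\mathcal K$.
\item For an observable $Y$ in the closure of $\Sigma(0,\pi)$, this gives $\widehat Y\colon\mathcal K\to\mathcal K$.
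\end{itemize}

All of these operators depend measurably on the variables in the spine. We write $\tr$ for the trace integrated over those variables, and we put $\|Z\|_p\coloneqq(\tr|Z|^p)^{1/p}$. Then $\tr$ is cyclic, and the norms $\|\cdot\|_p$ satisfy H\"older's inequality. By Fubini's theorem and symmetry,
\begin{gather}
 [A\cdot\Theta'\bar A']=T_AT_{A'}^*,\qquad [\Theta'\bar X]=[X]^*,\qquad (X\cdot RX')^{\wedge}=[X][X'],\label{eq: products}\\
 \E\Bigl[\prod_{j=0}^3R^jX_j\Bigr]=\tr\bigl([X_0][X_1][X_2][X_3]\bigr),\qquad \E[\Theta\bar Y\cdot Y']=\tr\bigl(\widehat Y^*\widehat{Y'}\bigr).\label{eq: traces}
\end{gather}
In particular, the corner transfer matrix $[1]=T_1T_1^*$ is a positive operator. We define
\[
 \rho\coloneqq[1]^4,\qquad\text{so that}\qquad[1]=\rho^{1/4}\quad\text{and}\quad\tr\rho=1.
\]
Thus $\|\rho^z\|_{1/z}=1$ for $0<z\leq1$.

For a test function $f$, we abbreviate $[\Phi_k(f)]$ and $\widehat{\Phi_k(f)}$ to $[f]$ and $\hat f$. If $f$ lives in $\Sigma(0,\pi/2)$, then \eqref{eq: products} gives
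\begin{equation}\label{eq: quarter turn}
 \hat f=[f]\rho^{1/4},\qquad\widehat{Rf}=\rho^{1/4}[f].
\end{equation}

\begin{lemma}\label{lemma: norms}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $f$ lives in $\Sigma(0,\pi/2)$, then $\|[f]\|_4$ is bounded in $k$.
\item If $f$ lives in $\Sigma(0,\pi/4)$, then $[f]=\w_f\,\rho^{1/8}$ for a Hilbert--Schmidt operator $\w_f$ on $\mathcal K$, and $\|\w_f\|_8$ is bounded in $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq: products} and \eqref{eq: traces},
\[
 \|[f]\|_4^4=\E_k\bigl[\Phi_k\bigl(f\otimes R\Theta'\bar f\otimes R^2f\otimes R^3\Theta'\bar f\bigr)\bigr].
\]
The four factors live in disjoint sectors, so the right-hand side converges. This proves (i).

For (ii), let $A=\Phi_k(f)$ and let $T_1^*=V\rho^{1/8}$ be the polar decomposition. Then $[f]=T_AT_1^*=\w_f\rho^{1/8}$ with $\w_f\coloneqq T_AV$. Moreover,
\[
 \|\w_f\|_8^8\leq\tr\bigl((T_AT_A^*)^4\bigr)=\|[f\otimes\Theta'\bar f]\|_4^4 .
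\]
The last expression is the expectation of $\Phi_k$ applied to a tensor product of eight test functions that live in the eight open wedges. It therefore converges.
\end{proof}

\section{The light cone}\label{sec: cone}

We first recall the construction of Osterwalder and Schrader \cite{os1}. Let $\alpha$ be a unit normal of one of the hyperplanes in Lemma~\ref{lemma: rp}. By that lemma, the form $\langle f,g\rangle_\alpha\coloneqq S(\Theta_\alpha\bar f\otimes g)$ is positive semidefinite on finite sums of test functions that live in $\{x\cdot\alpha>0\}$. Let $\cH_\alpha$ be the resulting Hilbert space.

By \ref{H1}, translations parallel to the hyperplane act isometrically, and $\tau_{t\alpha}$ is symmetric for $t\geq0$. Repeated use of the Cauchy--Schwarz inequality gives
\[
 \|\tau_{t\alpha}f\|\leq\|f\|^{1-2^{-j}}\|\tau_{2^jt\alpha}f\|^{2^{-j}},\qquad j\geq1 .
\]
Letting $j\to\infty$ and using \ref{H2}, we see that $\tau_{t\alpha}$ is a contraction. All these operators are strongly continuous in the translation vector. Hence $\tau_{t\alpha}=e^{-tH_\alpha}$ for a self-adjoint operator $H_\alpha\geq0$.

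For $\alpha=e_2$ we write $\cH$ and $H$, and we denote the vector defined by $f$ by $\hat f$. This agrees with the notation of Section~\ref{sec: corner}, as explained in Section~\ref{sec: limit space}. There are self-adjoint operators $P_j$, $j\neq2$, commuting with each other and with $H$, such that $\tau_s$ acts on $\cH$ as
\[
 \exp\Bigl(-s^2H+i\sum_{j\neq2}s^jP_j\Bigr),\qquad s=(s^1,\dots,s^d),\quad s^2\geq0.
\]

\begin{proposition}\label{proposition: cone}
For each $j\neq2$, the joint spectrum of $(H,P_j)$ is contained in $\{(E,p)\colon|p|\leq E\}$.
\end{proposition}

\begin{proof}
By symmetry we may take $j=1$. Let $f_0$ live in $\Sigma(0,\pi)$, and choose $t_0$ so large that $f\coloneqq\tau_{t_0e_2}f_0$ lives in $\Sigma(\pi/4,3\pi/4)$. Let $m$ be the joint spectral measure of $(H,P_1)$ in the vector $\hat f=e^{-t_0H}\hat f_0$. For $u,v>0$, set
\[
 F(u,v)\coloneqq S\bigl(\Theta\bar f\otimes\tau_{u(e_2+e_1)+v(e_2-e_1)}f\bigr)=\int e^{-(u+v)E+i(u-v)p}\,dm(E,p).
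\]
Both diagonal hyperplanes $\{x^2=\pm x^1\}$ separate $\Theta\bar f$ from $f$. Take $\alpha=(e_1+e_2)/\sqrt2$. Translation by $v(e_2-e_1)$ is a unitary operator $W(v)$ on $\cH_\alpha$, and
\[
 F(u,v)=\bigl\langle\Psi,e^{-\sqrt2uH_\alpha}W(v)\Psi'\bigr\rangle_\alpha
\]
for two vectors $\Psi$ and $\Psi'$ that do not depend on $u$ or $v$. So $F$ extends holomorphically to $\Re u>0$, with a bound that is independent of $v$. The other diagonal gives the same statement with $u$ and $v$ exchanged. By Lemma~\ref{lemma: cross}, $F$ extends to a holomorphic function on $\{|\arg u|+|\arg v|<\pi/2\}$, bounded by some constant $C$.

Fix $t>0$ and put $u=(t+s)/2$ and $v=(t-s)/2$. If $s\in\C$ and $|s|<t$, then $|\arg u|+|\arg v|<\pi/2$, by Thales' theorem. Lemma~\ref{lemma: lukacs} now gives
\[
 \int e^{yp-tE}\,dm(E,p)\leq C,\qquad -t<y<t.
\]
Taking $y=\pm(1-\varepsilon)t$ and letting $t\to\infty$, we find that $(1-\varepsilon)|p|\leq E$ holds $m$-almost everywhere, for every $\varepsilon\in(0,1)$. The spectral measure of $\hat f_0$ has the same null sets as $m$, and the vectors $\hat f_0$ span a dense subspace. The claim follows.
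\end{proof}

\begin{lemma}\label{lemma: analytic}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Suppose that $f$ lives in $\{x^i<c\}$ and $g$ lives in $\{x^i>c\}$. Then $s\mapsto S(f\otimes\tau_sg)$ is real analytic on $\{s\in\R^d\colon s^i>-\varepsilon\}$ for some $\varepsilon>0$.
\item The vectors $\hat f$ with $f$ living in $\Sigma(0,\pi/2)$ span a dense subspace of $\cH$. The same is true for $\Sigma(\pi/2,\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $i=2$ and $c=0$. For small $\varepsilon>0$, the function $g'\coloneqq\tau_{-\varepsilon e_2}g$ still lives in $\Sigma(0,\pi)$. Then $S(f\otimes\tau_sg)$ is a matrix element of $\exp(-(s^2+\varepsilon)H+i\sum_js^jP_j)$ between $(\Theta\bar f)^\wedge$ and $\hat g'$. By Proposition~\ref{proposition: cone}, this operator is holomorphic in $s$ on the set where $\Re s^2+\varepsilon>\sum_{j\ne2}|\Im s^j|$.

(ii) Let $\Psi\in\cH$ be orthogonal to all the vectors in question, and let $g$ live in $\Sigma(0,\pi)$. As in (i), the function $s\mapsto\langle\Psi,(\tau_{se_1}g)^\wedge\rangle$ is real analytic on $\R$. It vanishes for all large positive $s$ in the first case, and for all large negative $s$ in the second. Hence it vanishes at $s=0$, and so $\Psi=0$.
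\end{proof}

\section{Covariant test functions}\label{sec: covariant}

\subsection{Passing to the limit}\label{sec: limit space}
Let $\cE_k$ be the Hilbert space of operators on $\mathcal K$ with finite norm $\|\cdot\|_2$, for the $k$th measure. Fix a free ultrafilter on $\mathbb N$. From now on, limits in $k$ are taken along this ultrafilter.

Let $\cE$ be the space of bounded sequences $Z_k\in\cE_k$, modulo sequences that tend to zero. It is a Hilbert space with inner product $\lim_k\tr(Z_k^*Z_k')$. A uniformly bounded sequence of linear maps on the spaces $\cE_k$ defines a bounded linear map on $\cE$. By \eqref{eq: traces}, we obtain an isometric embedding $\cH\subset\cE$ by identifying the vector $\hat f\in\cH$ with the sequence of operators $\hat f$ from Section~\ref{sec: corner}.

Suppose that $f$ lives in $\Sigma(0,\pi/4)$. By \eqref{eq: quarter turn} and Lemma~\ref{lemma: norms}, we have $\hat f=\w_f\rho^{3/8}$. By H\"older's inequality,
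\begin{equation}\label{eq: holder}
 \|\rho^z\w_f\rho^{3/8-z}\|_2\leq\|\w_f\|_8,\qquad0\leq z\leq3/8,
\end{equation}
where $\rho^0$ denotes the identity. So the sequence on the left defines a vector in $\cE$.

\begin{definition}\label{def: covariant}
A test function $f$ living in $\Sigma(0,\pi/4)$ is \emph{covariant} if, as vectors in $\cE$,
\[
 \widehat{R_\theta f}=\rho^{\theta/2\pi}\,\w_f\,\rho^{3/8-\theta/2\pi}\qquad\text{for all }0<\theta<3\pi/4.
\]
\end{definition}

\subsection{A criterion for covariance}

\begin{proposition}\label{proposition: liouville}
Let $f$ live in $\Sigma(0,\pi/4)$. Suppose that $\theta\mapsto\widehat{R_\theta f}$ extends to a holomorphic $\cH$-valued function $\Psi$ on a strip $-\varepsilon<\Re\theta<3\pi/4+\varepsilon$. Suppose also that
\begin{equation}\label{eq: growth}
 \|\Psi(\theta)\|=o\bigl(e^{4|\Im\theta|}\bigr)\qquad\text{as }|\Im\theta|\to\infty,
\end{equation}
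uniformly for $0\leq\Re\theta\leq3\pi/4$. Then $f$ is covariant.
\end{proposition}

\begin{proof}
Left and right multiplication by $\rho$ are commuting positive operators on $\cE_k$. Denote them by $\lambda$ and $\lambda'$. For $M>1$, let $\Pi_M^+$, $\Pi_M^-$ and $\Pi_M$ be the joint spectral projections onto
\[
 \{\lambda\geq M\lambda'\},\qquad\{\lambda'\geq M\lambda\},\qquad\{M^{-1}\lambda'<\lambda<M\lambda'\},
\]
respectively. Then $1-\Pi_M\leq\Pi_M^++\Pi_M^-$. For $Z\in\cE_k$, $a\geq0$ and $b>0$, the spectral theorem gives
\begin{equation}\label{eq: tails}
 \|\Pi_M^+(\rho^aZ\rho^b)\|_2\leq M^{-b}\|\rho^{a+b}Z\|_2,\qquad\|\Pi_M^-(\rho^bZ\rho^a)\|_2\leq M^{-b}\|Z\rho^{a+b}\|_2 .
\end{equation}

We first check that both vectors in Definition~\ref{def: covariant} are limits of their images under $\Pi_M$ as $M\to\infty$. For the vector on the right, this follows from \eqref{eq: holder} and \eqref{eq: tails}. For the vector on the left, let $g$ live in $\Sigma(0,\pi/2)$. By \eqref{eq: quarter turn} and \eqref{eq: tails}, in $\cE$ we have
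\[
 \|\Pi_M^+\hat g\|\leq M^{-1/4}\|\widehat{Rg}\|,\qquad\|\Pi_M^-\widehat{Rg}\|\leq M^{-1/4}\|\hat g\| .
\]
By Lemma~\ref{lemma: analytic}(ii), both $\Pi_M^+$ and $\Pi_M^-$ therefore tend to zero strongly on $\cH$. So it is enough to prove the identity in Definition~\ref{def: covariant} after applying $\Pi_M$, for a fixed $M$.

For $\theta\in\C$, let $E(\theta)\coloneqq\Pi_M(\lambda/\lambda')^{\theta/2\pi}$. This defines an entire family of operators on $\cE$ which is bounded on vertical strips. It satisfies $E(\theta)E(\theta')=E(\theta+\theta')$ and $E(0)=\Pi_M$. Put
\[
 \Delta(\theta)\coloneqq E(-\theta)\Psi(\theta).
\]
If $0<\theta<\pi/4$, then $R_\theta f$ lives in $\Sigma(0,\pi/2)$, and \eqref{eq: quarter turn} gives
\[
 E(-\pi/2)\Psi(\theta+\pi/2)=E(-\pi/2)\bigl(\rho^{1/4}[R_\theta f]\bigr)=\Pi_M\bigl([R_\theta f]\rho^{1/4}\bigr)=\Pi_M\Psi(\theta).
\]
Thus $\Delta(\theta+\pi/2)=\Delta(\theta)$ for these $\theta$. By the identity theorem, $\Delta$ extends to an entire function of period $\pi/2$.

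Write $\Delta(\theta)=\sum_{j\in\Z}c_je^{4ij\theta}$. Computing $c_j$ by integrating along the line $\Im\theta=b$, and using \eqref{eq: growth}, we get $\|c_j\|\leq e^{4jb}\,o(e^{4|b|})$. Letting $b\to-\infty$ or $b\to+\infty$, we conclude that $c_j=0$ for $j\neq0$. So $\Delta$ is constant. For $0<\theta<3\pi/4$, it follows that
\[
 \Pi_M\widehat{R_\theta f}=E(\theta)\Delta(\theta)=E(\theta)\Delta(0)=E(\theta)\bigl(\w_f\rho^{3/8}\bigr)=\Pi_M\bigl(\rho^{\theta/2\pi}\w_f\rho^{3/8-\theta/2\pi}\bigr),
\]
as required.
\end{proof}

Test functions of degree zero trivially satisfy the criterion. We now verify it in two further cases. The first is the only place where \ref{H3} is used.

\subsection{Test functions of degree one}

\begin{lemma}\label{lemma: degree one}
Every test function of degree one that lives in $\Sigma(0,\pi/4)$ is covariant.
\end{lemma}

\begin{proof}
Write points of $\R^d$ as $(s,t,y)$ with $y\in\R^{d-2}$. Let $\cH_1\subset\cH$ be the closed span of the vectors of degree one. Let $h\in C_c^\infty(\R^{d-2})$, and let $\chi_\delta$ be a smooth approximate identity in the plane, centered at a point $(s,t)$ with $t>0$.

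As $\delta\to0$, the vectors $(\chi_\delta\otimes h)^\wedge$ stay bounded, since $S_2$ is locally bounded away from the origin. Their inner products with any $\hat g$ of degree one converge, since the convolution of $S_2$ with a test function is continuous. Hence they converge weakly to a vector $\psi_h(s,t)\in\cH_1$, which is linear in $h$. Taking inner products with vectors of degree one, we see that
\begin{equation}\label{eq: psi}
 \psi_h(s,t)=e^{-(t-t')H+isP_1}\psi_h(0,t'),\qquad0<t'<t,
\end{equation}
and that $\hat g=\int\psi_{g(s,t,\cdot)}(s,t)\,ds\,dt$ for every $g$ of degree one living in $\Sigma(0,\pi)$.

By \ref{H3}, we have $|S_2(x)|\leq\omega(|x|)|x|^{-d-6}$ for a continuous non-decreasing function $\omega$ with $\omega(0)=0$. If $h$ is supported in a fixed ball and $t$ is bounded, it follows that
\begin{equation}\label{eq: psi bound}
 \|\psi_h(0,t)\|^2\leq C\|h\|_\infty^2\int_{|y|\leq C}\frac{\omega\bigl((4t^2+|y|^2)^{1/2}\bigr)}{(4t^2+|y|^2)^{(d+6)/2}}\,dy=\|h\|_\infty^2\cdot o(t^{-8})
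\end{equation}
as $t\to0$. For the last step, substitute $y=ty'$ in the integral over $\R^{d-2}$ and use dominated convergence.

By Proposition~\ref{proposition: cone}, formula \eqref{eq: psi} extends $\psi_h$ holomorphically to $\{(s,t)\in\C^2\colon\Re t>|\Im s|\}$. It also gives
\[
 \|\psi_h(s,t)\|\leq\|\psi_h(0,t')\|,\qquad t'\coloneqq\tfrac12\bigl(\Re t-|\Im s|\bigr).
\]
If $(s,t)=r(\cos\zeta,\sin\zeta)$ with $r>0$ and $0<\Re\zeta<\pi$, then
\[
 \Re t-|\Im s|=r\sin(\Re\zeta)\,e^{-|\Im\zeta|}.
\]

Now let $f$ be as in the statement, and put $h_{r,\vartheta}\coloneqq f(r\cos\vartheta,r\sin\vartheta,\cdot)$. For real $\theta$ near $[0,3\pi/4]$,
\[
 \widehat{R_\theta f}=\iint\psi_{h_{r,\vartheta}}\bigl(r\cos(\vartheta+\theta),\,r\sin(\vartheta+\theta)\bigr)\,r\,dr\,d\vartheta .
\]
Here $(r,\vartheta)$ ranges over a compact subset of $(0,\infty)\times(0,\pi/4)$. So the right-hand side is holomorphic in a strip as in Proposition~\ref{proposition: liouville}. On $0\leq\Re\theta\leq3\pi/4$, the corresponding $t'$ is comparable to $e^{-|\Im\theta|}$. Hence \eqref{eq: psi bound} implies \eqref{eq: growth}, and $f$ is covariant.
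\end{proof}

\subsection{From invariance to covariance}
We say that $S$ is \emph{invariant up to degree $n$} if $S(R_\theta f)=S(f)$ for all real $\theta$ and all test functions $f$ of degree at most $n$.

\begin{lemma}\label{lemma: invariance to covariance}
If $S$ is invariant up to degree $2n$, then every test function of degree at most $n$ that lives in $\Sigma(0,\pi/4)$ is covariant.
\end{lemma}

\begin{proof}
Let $f$ be such a function. For small $\varepsilon>0$, the function $R_af$ lives in $\Sigma(0,\pi)$ for all $a\in J\coloneqq(-\varepsilon,3\pi/4+\varepsilon)$. Since $\Theta R_a=R_{-a}\Theta$, invariance gives
\[
 \bigl\langle\widehat{R_af},\widehat{R_bf}\bigr\rangle=S\bigl(R_{-a}\Theta\bar f\otimes R_bf\bigr)=S\bigl(\Theta\bar f\otimes R_{a+b}f\bigr),\qquad a,b\in J.
\]
By Lemma~\ref{lemma: widder}, this equals $\int e^{-(a+b)p}\,dm(p)$ for some positive measure $m$. So the map $e^{-ap}\mapsto\widehat{R_af}$ extends to an isometry into $\cH$, defined on the closed span of the functions $e^{-ap}$, $a\in J$, in $L^2(m)$.

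The function $\theta\mapsto e^{-\theta p}\in L^2(m)$ is holomorphic for $\Re\theta\in J$. By the identity theorem, it takes its values in this closed span. Its norm depends only on $\Re\theta$. Its image under the isometry therefore satisfies the hypotheses of Proposition~\ref{proposition: liouville}.
\end{proof}

\section{Rotation invariance}\label{sec: proof}

Let $L\coloneqq\frac{d}{d\theta}R_\theta\big|_{\theta=0}$. This is a first order differential operator on test functions, and $L(f\otimes g)=Lf\otimes g+f\otimes Lg$. Define $\dot S(f)\coloneqq S(Lf)$, and let $\dot S_m$ be its restriction to degree $m$. Then $S$ is invariant up to degree $n$ if and only if $\dot S_m=0$ for all $m\leq n$.

For $s\in\R^d$, we have
\begin{equation}\label{eq: commutator}
 L\tau_s=\tau_s(L+\ell_s),
\end{equation}
where $\ell_s$ is the generator of a simultaneous translation of all arguments and depends linearly on $s$. By \ref{H1}, we have $S(\ell_sf)=0$. Hence $\dot S$ is translation invariant.

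\subsection{Four clusters in four wedges}
Consider the wedges
\[
 W_1=\Sigma(-\tfrac{3\pi}4,-\tfrac\pi2),\qquad W_2=\Sigma(-\tfrac\pi4,0),\qquad W_3=\Sigma(0,\tfrac\pi4),\qquad W_4=\Sigma(\tfrac\pi2,\tfrac{3\pi}4).
\]

\begin{proposition}\label{proposition: four wedges}
Suppose that every test function of degree at most $n$ living in $\Sigma(0,\pi/4)$ is covariant. If $g_j$ has degree at most $n$ and lives in $W_j$ for $j=1,\dots,4$, then
\[
 \dot S(g_1\otimes g_2\otimes g_3\otimes g_4)=0.
\]
\end{proposition}

\begin{proof}
Fix $0<\theta<\pi/4$ and put $z=\theta/2\pi$. For a covariant $f$, define
\[
 Y_f\coloneqq\rho^z\w_f\rho^{1/8-z},\qquad D_f\coloneqq[R_\theta f]-Y_f .
\]
By Lemma~\ref{lemma: norms} and H\"older's inequality, $[R_\theta f]$, $Y_f$ and $D_f$ are bounded in $\|\cdot\|_4$. Using \eqref{eq: quarter turn} and Definition~\ref{def: covariant} at the angles $\theta$ and $\theta+\pi/2$, we get
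\begin{equation}\label{eq: null}
 \|D_f\rho^{1/4}\|_2\to0,\qquad\|\rho^{1/4}D_f\|_2\to0 .
\end{equation}

\emph{Step 1.} Let $X$ be any sequence of operators that is bounded in $\|\cdot\|_4$. Then $D_fX$ and $XD_f$ define vectors in $\cE$, and we claim that both are orthogonal to $\cH$. Let $g$ live in $\Sigma(0,\pi/2)$. By \eqref{eq: quarter turn}, H\"older's inequality and cyclicity of the trace,
\begin{align*}
 \bigl|\tr\bigl(\widehat{Rg}^{\,*}D_fX\bigr)\bigr|&=\bigl|\tr\bigl([g]^*\rho^{1/4}D_fX\bigr)\bigr|\leq\|[g]\|_4\,\|\rho^{1/4}D_f\|_2\,\|X\|_4,\\
 \bigl|\tr\bigl(\hat g^*XD_f\bigr)\bigr|&=\bigl|\tr\bigl([g]^*XD_f\rho^{1/4}\bigr)\bigr|\leq\|[g]\|_4\,\|X\|_4\,\|D_f\rho^{1/4}\|_2 .
\end{align*}
Both bounds tend to zero by \eqref{eq: null}. The claim now follows from the two density statements in Lemma~\ref{lemma: analytic}(ii).

\emph{Step 2.} Let $f_1$ and $f_2$ be covariant, and put
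\[
 F\coloneqq f_1\otimes Rf_2,\qquad Q_F\coloneqq\w_{f_1}\rho^{1/8}\w_{f_2}.
\]
By \eqref{eq: products}, we have $\hat F=Q_F\rho^{1/8}$ and $\widehat{R_\theta F}=[R_\theta f_1][R_\theta f_2]$. Also $Y_{f_1}Y_{f_2}=\rho^zQ_F\rho^{1/8-z}$. Therefore
\[
 \widehat{R_\theta F}-\rho^zQ_F\rho^{1/8-z}=D_{f_1}[R_\theta f_2]+Y_{f_1}D_{f_2},
\]
and this vector is orthogonal to $\cH$ by Step 1.

\emph{Step 3.} Let $F'=f_3\otimes Rf_4$ be another function of the same form. We apply Step 2 to $F$ and to $F'$, and use cyclicity of the trace. This gives
\[
 \bigl\langle\widehat{F'},\widehat{R_\theta F}\bigr\rangle=\lim_k\tr\bigl(\rho^{1/4-z}Q_{F'}^*\rho^zQ_F\bigr)=\bigl\langle\widehat{R_\theta F'},\hat F\bigr\rangle .
\]
In terms of $S$, this says that
\[
 S\bigl(\Theta\bar F'\otimes R_\theta F\bigr)=S\bigl(R_{-\theta}\Theta\bar F'\otimes F\bigr),\qquad0<\theta<\pi/4 .
\]
Differentiating at $\theta=0$, we obtain $\dot S(\Theta\bar F'\otimes F)=0$. To finish, choose $f_1=g_3$, $f_2=R^{-1}g_4$, $f_3=\Theta\bar g_2$ and $f_4=R^{-1}\Theta\bar g_1$. All four live in $\Sigma(0,\pi/4)$, and $\dot S$ is symmetric in its arguments.
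\end{proof}

\subsection{Sliding points into the wedges}
Let $\mathbf x=(x_1,\dots,x_m)$ be a configuration of distinct points. Suppose that the hyperplane $\{x^i=c\}$ contains none of them, and let $s\in\R^d$ satisfy $s^i\geq0$. A \emph{slide} adds $s$ to each point of $\mathbf x$ that lies in $\{x^i>c\}$ and leaves the other points fixed. The new configuration again consists of distinct points.

\begin{lemma}\label{lemma: slide}
If $\mathbf x\in\supp\dot S_m$ and $\mathbf x'$ is obtained from $\mathbf x$ by a slide, then $\mathbf x'\in\supp\dot S_m$.
\end{lemma}

\begin{proof}
Suppose that $\dot S_m$ vanishes near $\mathbf x'$. Let $f$ and $g$ be test functions supported in small neighborhoods of the fixed part and the moving part of $\mathbf x$, respectively. By \eqref{eq: commutator},
\[
 \dot S(f\otimes\tau_{s'}g)=S(Lf\otimes\tau_{s'}g)+S\bigl(f\otimes\tau_{s'}(L+\ell_{s'})g\bigr).
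\]
By Lemma~\ref{lemma: analytic}(i), this is a real analytic function of $s'$ on a half-space that contains both $0$ and $s$. If the two neighborhoods are small enough, it vanishes for $s'$ near $s$. Hence $\dot S(f\otimes g)=0$. Such products span a dense subspace of the test functions supported near $\mathbf x$, so $\mathbf x\notin\supp\dot S_m$.
\end{proof}

\begin{proposition}\label{proposition: covariance to invariance}
If every test function of degree at most $n$ living in $\Sigma(0,\pi/4)$ is covariant, then $S$ is invariant up to degree $4n$.
\end{proposition}

\begin{proof}
Assume for contradiction that $\mathbf x\in\supp\dot S_m$ for some $m\leq4n$.

Suppose that two points of $\mathbf x$ have the same second coordinate. Then they are separated by a hyperplane $\{x^i=c\}$ with $i\neq2$ that contains no point of $\mathbf x$. A slide by a small non-zero multiple of $e_2$ removes this coincidence and creates no new one. By Lemma~\ref{lemma: slide}, we may therefore assume that the second coordinates of the points are distinct.

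Order the points by their second coordinate, and divide them into four consecutive groups of at most $n$ points each. Some groups may be empty. Let $v_j$ be the unit vector in the $(x^1,x^2)$-plane that bisects $W_j$. The second coordinates of $v_1,\dots,v_4$ are
\[
 -\sin\tfrac{3\pi}8<-\sin\tfrac\pi8<\sin\tfrac\pi8<\sin\tfrac{3\pi}8 .
\]
For $r>0$, we may therefore slide by $r(v_{j+1}-v_j)$ across the gap between groups $j$ and $j+1$, for $j=1,2,3$. We then translate the whole configuration by $rv_1$. In total, group $j$ has been moved by $rv_j$. By Lemma~\ref{lemma: slide} and translation invariance, the resulting configuration lies in $\supp\dot S_m$.

For large $r$, group $j$ lies in $W_j$ for each $j$. By Proposition~\ref{proposition: four wedges} and the density of tensor products, $\dot S_m$ vanishes near such a configuration. This is a contradiction.
\end{proof}

\subsection{Proof of the main result}

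\begin{proof}[Proof of Theorem~\ref{theorem: main}]
By Lemma~\ref{lemma: degree one} and Proposition~\ref{proposition: covariance to invariance}, $S$ is invariant up to degree $4$. If $S$ is invariant up to degree $2n$, then Lemma~\ref{lemma: invariance to covariance} and Proposition~\ref{proposition: covariance to invariance} show that it is invariant up to degree $4n$. By induction, $S$ is invariant under $R_\theta$ for all $\theta$, in all degrees.

The rotations $R_\theta$ and the signed permutations of the coordinates generate the orthogonal group. Together with \ref{H1}, this proves the theorem.
\end{proof}

\subsection{The critical Ising model}\label{sec: ising}
We use the following standard facts about the critical free state in $d\geq3$; see also \cite{adc,dc}. The state is translation invariant, and its odd correlations vanish. By the inequalities of Messager and Miracle-Sol\'e \cite{mms}, $\Gamma$ is non-increasing and
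\begin{equation}\label{eq: mms}
 \Gamma(|x|_1)\leq\langle\sigma_0\sigma_x\rangle\leq\Gamma(|x|_\infty).
\end{equation}
By Simon's inequality \cite{simon} and the infrared bound \cite{fss},
\begin{equation}\label{eq: ising bounds}
 cn^{1-d}\leq\Gamma(n)\leq Cn^{2-d},\qquad n\geq1 .
\end{equation}
Finally, every even correlation is non-negative and, by Newman's inequality \cite{newman}, at most the sum over pairings of products of two-point functions.

\begin{proof}[Proof of Corollary~\ref{corollary: ising}]
We may assume that $\gamma>0$. By \eqref{eq: regular scales}, \eqref{eq: mms} and the monotonicity of $\Gamma$, the rescaled two-point function is at most $C\max(1,|x|_\infty^{-\gamma})$. By Newman's inequality, for each $\delta>0$ the rescaled $n$-point functions are bounded on $\{|x_i-x_j|\geq\delta\text{ for all }i\neq j\}$, uniformly in $k$.

Weak-$*$ compactness and a diagonal argument now give a subsequence along which $\langle\Phi_k(f)\rangle$ converges for all test functions. Any such limit obeys the same bounds, so it satisfies \ref{H2} and \ref{H3}. By Remark~\ref{remark: infinite volume}, it is a continuum limit and satisfies \ref{H1}. Hence Theorem~\ref{theorem: main} applies.

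It remains to construct suitable scales. Let $\varpi(t)\coloneqq\min(t^d,t^{1/2})$. For each integer $k\geq1$, let $L_k$ maximize $\Gamma(n)\varpi(n/k)$ over $n\geq1$. A maximizer exists by the upper bound in \eqref{eq: ising bounds}. By the lower bound,
\[
 (L_k/k)^d\geq\Gamma(L_k)\varpi(L_k/k)\geq\Gamma(k)\geq ck^{1-d},
\]
so $L_k\to\infty$. For every $n\geq1$, maximality gives
\[
 \frac{\Gamma(n)}{\Gamma(L_k)}\leq\frac{\varpi(L_k/k)}{\varpi(n/k)}\leq\max\Bigl\{\Bigl(\frac{L_k}n\Bigr)^d,\Bigl(\frac{L_k}n\Bigr)^{1/2}\Bigr\}.
\]
Thus \eqref{eq: regular scales} holds with $\gamma=d$. By \eqref{eq: mms}, each limiting two-point function is at least $1$ for $|x|_1<1$, and at most $|x|_\infty^{-1/2}$ for $|x|_\infty>1$. This completes the proof.
\end{proof}

\end{document}
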